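\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inn}{int}

\title{Optimal Exact Recovery in the Weighted Stochastic\\ Block Model on an Arbitrary Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

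\begin{document}
\maketitle

\begin{abstract}
Sharp guarantees for community recovery are known when the measured pairs of nodes follow a regular pattern, such as a complete, Erd\H{o}s--R\'enyi or geometric graph. We study the two-community weighted stochastic block model on an \emph{arbitrary} graph $G$ with $n$ nodes. Each edge carries a weight drawn from $P$ if its endpoints share a community and from $Q$ otherwise, where $P$ and $Q$ are any two fixed distributions. Let $I$ be their R\'enyi divergence of order $1/2$. We show that the optimal probability of failing to recover the communities is the probability that $G$ becomes disconnected when each edge is deleted with probability $e^{-I/2}$, up to a factor $n^{o(1)}$ and a superpolynomially small term. We then give a polynomial-time algorithm that attains this error exponent, to any prescribed accuracy, on every graph. Thus exact recovery with polynomially small error has no statistical--computational gap on any graph. Nothing is assumed about degrees, expansion or geometry.
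\end{abstract}

\section{Introduction}

The stochastic block model (SBM) is the standard setting for the theory of community estimation, and its limits are now known in detail~\cite{Abbe}. For networks with weighted edges, Xu, Jog and Loh~\cite{XJL} showed that one number controls the optimal error: the R\'enyi divergence $I$ of order $1/2$ between the within-community and between-community weight distributions. They also showed that a tractable algorithm attains this error. In their model every pair of nodes is measured in the same way, and they close by asking what happens when this homogeneity fails, for instance when degrees vary.

In applications the pattern of measurements is rarely homogeneous. Genetic reads link nearby sites, sensors are compared only within range, and social networks mix hubs, dense groups and thin bridges. It is therefore natural to let the measured pairs form an arbitrary graph~\cite{ABBS,CSG}. Two questions arise. \emph{Which property of the graph decides whether the communities can be recovered? When they can be recovered, can this be done efficiently?} The second question is the harder one, since maximum likelihood is a weighted maximum cut problem. To our knowledge, sharp answers have been obtained only for particular families of graphs, by algorithms that use the expansion or the geometry of the family.

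We answer both questions for all graphs, for exact recovery with polynomially small error. The optimal failure probability has the same exponent as the probability that the graph falls apart when each edge is deleted with probability $e^{-I/2}$. A polynomial-time algorithm attains this exponent to any prescribed accuracy. The algorithm is the main contribution of the paper.

The usual approach is to compute a rough labeling and then refine it locally. On a general graph it meets two obstacles. First, the rough labeling may be wrong on a whole region, and no local step repairs such an error. We overcome this by adding quadratic penalties to a semidefinite program. The penalties make its accuracy on a given small set of nodes a Lipschitz function of the noise, so that accuracy on average becomes accuracy with overwhelming probability. Second, the evidence needed to correct an error may lie polynomially far away, along a thin part of the graph. We solve such parts by exact maximum likelihood and then treat each one as a single, slightly unreliable node.

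Section~\ref{sec:model} defines the model, and Section~\ref{sec:overview} summarizes the results and earlier work. Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:main} states the theorems, and Section~\ref{sec:sketch} reduces the upper bound to five propositions. Section~\ref{sec:conc} lists open problems. The appendices contain the remaining proofs.

\paragraph{Notation:} We write $\ell=\log n$. A \emph{cut} of a multigraph is an unordered partition of its vertices into two nonempty sets. We name it by either side $S$, and $\partial S$ is the set of edges that cross it. The letter $C$ denotes a constant that may change from line to line and does not depend on $n$ or the graph. All statements are for $n$ large enough in terms of the constants.

\section{Model and problem formulation}\label{sec:model}

\subsection{Weighted stochastic block model on a graph}

Fix distinct probability distributions $P$ and $Q$ on any measurable space, with densities $p$ and $q$ with respect to a common measure.

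\begin{definition}
Let $G=(V,E)$ be a simple graph on $n$ nodes. Draw $\sigma\in\{\pm1\}^V$ uniformly. Given $\sigma$, draw independent weights $A_{ij}$, $ij\in E$, from $P$ if $\sigma_i=\sigma_j$ and from $Q$ otherwise. We observe $G$ and $A$.
\end{definition}

Taking $P=\mathrm{Ber}(1-\alpha)$ and $Q=\mathrm{Ber}(\alpha)$ gives the censored block model~\cite{ABBS}. General Bernoulli laws on a random geometric graph give the geometric SBM~\cite{ABS}. An Erd\H{o}s--R\'enyi graph gives the model of~\cite{XJL} with equal edge probabilities and fixed weight densities. We put
\[
z=\int\sqrt{pq},\qquad I=-2\log z,\qquad \tau=I/2 .
\]
We assume $z>0$, since otherwise each weight reveals $\sigma_i\sigma_j$ and our results are trivial.

\subsection{Community estimation}

The error of an estimator $\hat\sigma$ is $\err_G(\hat\sigma)=\PP(\hat\sigma\notin\{\sigma,-\sigma\})$. Estimators may be randomized, and they know $P$ and $Q$. Some such knowledge is necessary: on a bipartite graph, exchanging $P$ and $Q$ has the same effect as flipping the labels of one side.

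When we count running time, real arithmetic, evaluating $p$ and $q$, and drawing a sample from $P$, $Q$ or a Gaussian each take one step.

We often use the Bhattacharyya bound. If a labeling changes the true product $\sigma_i\sigma_j$ on $k$ given edges, then these edges are at least as likely under it as under $\sigma$ with probability at most $z^k$.

\subsection{Connectivity under edge deletion}

Delete each edge of $G$ independently with probability $e^{-t}$, and let $K_t$ be the number of components that remain. Define
\[
U_G(t)=\PP(K_t>1),\qquad Z_G(t)=\sum_{\text{cuts }S}e^{-t|\partial S|}=\E\bigl[2^{K_t-1}-1\bigr].
\]
The function $U_G$ is known as the unreliability of the network.

\section{Overview of main results}\label{sec:overview}

\begin{theorem*}[Informal statement]
On every graph $G$, every estimator has error at least $n^{-o(1)}U_G(I/2)$. For each $\eta>0$, a polynomial-time algorithm has error at most $n^{\eta}U_G(I/2)$ on every graph. Both bounds hold up to an additive term $n^{-M}$, with $M$ as large as desired.
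\end{theorem*}

In this sense, a noisy weight is worth exactly as much as a noiseless one that is lost with probability $e^{-I/2}$, both statistically and computationally.

\subsection{Relation to previous work}

Abbe, Bandeira, Bracher and Singer~\cite{ABBS} studied exact recovery from binary measurements on a given graph. Their sufficient conditions depend on the Cheeger constant for maximum likelihood, and on the spectral gap for semidefinite programming. Chen, Suh and Goldsmith~\cite{CSG} allowed general weight distributions. They gave information-theoretic conditions in terms of the minimum cut, which match in order for sufficiently homogeneous graphs. Guruswami, Hsieh, Kothari and Manohar~\cite{GHKM} combined expander decomposition with semidefinite programming to denoise most edges of an arbitrary graph, at the cost of logarithmic factors in the degree.

Efficient algorithms that reach the sharp threshold are known for Erd\H{o}s--R\'enyi graphs~\cite{HWX}, for rings, lines and grids~\cite{CKST}, and for random geometric graphs~\cite{GNW}. Those algorithms are far faster than ours, but each is tied to its family. Degree-corrected models without weights are treated in~\cite{GMZZ,Arts}.

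Percolation appears in the impossibility bounds of Polyanskiy and Wu~\cite{PW} and of Abbe and Boix-Adser\`a~\cite{AB}. These bounds hold on every graph, but they are one-sided and use a different deletion probability. Karger~\cite{Kar20} compared $U_G$ with $Z_G$. Lemma~\ref{lem:perc} contains the form of this comparison that we need.

Our results do not contain those of~\cite{XJL}, which cover more communities, partial recovery, and unknown distributions that vary with $n$. We remove the homogeneity of the measurements, for exact recovery of two communities.

\section{Estimation algorithm}\label{sec:alg}

Fix $\eta\in(0,1]$ and $M\ge1$. Our guarantee is empty if $U_G(\tau)>n^{-\eta}$. Otherwise Proposition~\ref{prop:reg} gives constants $c>0$ and $0<\varepsilon<\min(1,\tau/4)$ such that
\begin{equation}\label{eq:standing}
\text{every cut has at least $c\ell$ edges},\qquad Z_G(\tau-2\varepsilon)\le1 .
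\end{equation}
We assume \eqref{eq:standing}. On other inputs the algorithm is simply stopped when it exceeds its time bound. Set
\begin{gather*}
L=\frac{M+5}{\varepsilon},\qquad B_0=2^{\lceil24L/c\rceil}+1,\qquad B_1=B_0+\lceil 3L/c\rceil,\\
\Delta=9LB_1,\qquad \eta'=\frac{\eta}{8\tau},\qquad \gamma=\frac{\eta'}{B_1^2}.
\end{gather*}
Next choose a small constant $\delta>0$, then a large constant $B>\max(8L,c)$, and put $r=\lceil B/c\rceil$.

\subsection{Outline of algorithm}

\begin{enumerate}
\item \textbf{Contraction.} There are $n-1$ rounds. Each round determines the relative label of one pair of vertices and merges them. The remaining steps describe one round.
\item \textbf{Partition.} Sets with few outgoing edges are labeled by maximum likelihood and become \emph{pieces}. The pieces are grouped into well-connected \emph{clusters}, which are subdivided into \emph{cells}.
\item \textbf{Initialization.} Penalized semidefinite programs orient the pieces near a chosen edge, with a bounded number of mistakes.
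\item \textbf{Refinement.} A local likelihood comparison decides the relative label of the ends of that edge.
\end{enumerate}

\subsection{Contraction}

At the start of a round, $V$ is divided into classes, and the labels within each class are known up to a common sign. Let $\Gamma$ be the multigraph obtained by contracting the classes and removing loops. Let $x_u$ be the label of a fixed representative of the class $u$. Every cut of $\Gamma$ is a cut of $G$, so $\Gamma$ satisfies \eqref{eq:standing}.

The round selects two vertices $u,v$ of $\Gamma$ \emph{without looking at the weights}, and then estimates $x_ux_v$. If some two vertices are joined by more than $L\ell$ edges, we select them and apply the likelihood ratio test to these edges. Assume from now on that there are no such vertices.

\subsection{Partition}\label{sec:partition}

\begin{definition}
For a set $a$ of vertices of $\Gamma$ and $S\subseteq a$, let $\beta(S)$ be the number of edges from $S$ to the complement of $a$. We call $a$ a \emph{piece} if it is a single vertex, or if $0<|\partial a|\le8L\ell$ and
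\begin{equation}\label{eq:linked}
|E(S,a\setminus S)|\ge\tfrac12\min\{\beta(S),\beta(a\setminus S)\}\qquad\text{for all }S\subseteq a .
\end{equation}
\end{definition}

Condition \eqref{eq:linked} is the well-linkedness used in routing problems~\cite{CKS}. Let $\hat x_a$ maximize the likelihood of the edges inside $a$, with ties broken by a fixed rule. The \emph{list} of $a$ consists of $\pm\hat x_a$ and all labelings obtained from these by flipping one side of a cut of $\Gamma[a]$ with at most $L\ell$ edges.

Given a partition into pieces, contract them to obtain a loopless multigraph $\Pi$. The degree of $a$ in $\Pi$ is $d_a\ge c\ell$. For a set $H$ of pieces, let $E_H$ be the edges of $\Pi$ within $H$, and put
\[
\vol(H)=\sum_{a\in H}d_a,\qquad \nu_H(a)=\frac{d_a}{\vol(H)},\qquad \cE(f)=\sum_{ab\in E_H}(f(a)-f(b))^2 .
\]
A piece is a \emph{hub} if $d_a\ge B\ell$, so every hub is a single vertex. A \emph{probe} $T\subseteq H$ is either one hub or a set of $r$ pieces that are not hubs. Let $\pi_T$ be the average of $\nu_H$ and the uniform distribution on $T$. We call $H$ a \emph{cluster} if, for all $f:H\to\mathbb R$, all $a,b\in H$ and all probes $T\subseteq H$,
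\begin{equation}\label{eq:cluster}
(f(a)-f(b))^2\le\frac{C_\delta}{\ell}\cE(f),\quad
\Var_{\nu_H}f\le\frac{C_\delta\ell^5}{\vol(H)}\cE(f),\quad
\Var_{\pi_T}f\le\frac{C_\delta}{B^{3/4}\ell}\cE(f).
\end{equation}
The constant $C_\delta$ comes from Proposition~\ref{prop:partition} and does not depend on $B$. Starting from single vertices as pieces, we proceed as follows.
\begin{enumerate}
\item[P1.] If $\vol(\Pi)\le\ell/\delta$, there are at most $1/(c\delta)$ pieces. Select any $u\ne v$, maximize the likelihood over the product of the lists, read off $x_ux_v$, and end the round.
\item[P2.] Partition $\Pi$ into clusters, as in Proposition~\ref{prop:partition}.
\item[P3.] Split the clusters repeatedly along cuts that have at most $2L\ell$ edges and at least $B_0$ pieces on each side. The sets that remain when no such cut exists are the \emph{cells}.
\item[P4.] Suppose a cell has at least $B_0$ pieces, volume at most $\ell/\delta$, and at most $8L\ell$ outgoing edges in $\Pi$. Repartition its vertices into fewer than $B_0$ pieces, compute their lists, and return to P1. If there is no such cell, go on to initialization.
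\end{enumerate}

\subsection{Initialization}\label{sec:init}

\paragraph{Smoothed signs:} Let $F_0=\{p>q\}$. Turn a weight into a random sign with conditional mean $\mathbf 1_{F_0}-\frac12(P(F_0)+Q(F_0))$. This sign has mean $\theta_0>0$ under $P$ and $-\theta_0$ under $Q$. After correcting for the known signs within classes, an edge $e$ between vertices $u\in a$ and $v\in b$ gives $s_e=x_ux_v\xi_e$. The $\xi_e$ are independent signs of mean $\theta_0$, independent of $\sigma$.

Let $\chi$ be truncation to $[-1,1]$. With independent $N(0,16/\varepsilon)$ variables $g$, define
\begin{equation}\label{eq:Y}
Y_e=\chi(s_e+g_e)\,\chi(\hat x_a(u)+g_{a,e})\,\chi(\hat x_b(v)+g_{b,e}),\qquad \theta=\theta_0\,\bigl(\E\chi(1+g)\bigr)^3 .
\end{equation}
The \emph{orientation} $y_a$ of a piece is the majority value of $\hat x_a(u)x_u$ over the edges leaving $a$, where $u$ is the end in $a$. Ties go to $+1$. We regard $Y_e$ as a measurement of $y_ay_b$.

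\paragraph{The penalized program:} Fix a cluster $H$. A \emph{schedule} is a sequence $T_1,\dots,T_J$ in which each term is a probe in $H$ or is empty. Write $\pi_j=\pi_{T_j}$, with $\pi_\emptyset=0$. Over positive semidefinite $H\times H$ matrices $X$ with unit diagonal, we maximize
\begin{equation}\label{eq:sdp}
\sum_{e\in E_H}\bigl(Y_eX_e-\kappa X_e^2\bigr)-h\sum_{j=1}^J\sum_{a,b}\pi_j(a)\pi_j(b)X_{ab}^2,\qquad \kappa=\frac\theta{16},\quad h=\sqrt B\,\ell .
\end{equation}
Here $X_e=X_{ab}$ for $e=ab$. Among the sign vectors of the columns of the solution $X$, let $w^{T_1}$ be one that maximizes $\sum_{a,b}\pi_1(a)\pi_1(b)X_{ab}w_aw_b$. The quality of the solution is measured by
\[
D_j=\sum_{a,b}\pi_j(a)\pi_j(b)\,(1-y_ay_bX_{ab}).
\]

\paragraph{Two neighborhoods:} Let $e\in E_H$ join the pieces $a$ and $b$. Let $N(e)$ consist of the pieces reached from $a$ or $b$ by a path in $H$ with at most $4r$ steps, in which only the last piece may be a hub. Then
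\begin{equation}\label{eq:congestion}
|N(e)|\le\ell^C,\qquad |\{e\in E_H:a'\in N(e)\}|\le\ell^Cd_{a'}\quad\text{for every piece }a'.
\end{equation}
If $e$ lies within a cell $\cC$, let $N'(e)$ consist of the pieces reached from $a$ or $b$ by a path in $\cC$ with at most $B_1$ steps such that
\begin{itemize}
\item every piece on the path meets at most $\Delta\ell$ edges of $E_\cC$, and
\item consecutive pieces are joined by at least $\gamma\ell$ edges.
\end{itemize}
Paths with zero steps are allowed in both definitions.

\paragraph{Selecting the pair:} A \emph{random probe} of $H$ is obtained by drawing $e'$ uniformly from $E_H$, and then drawing uniformly from the probes contained in $N(e')$ together with the empty set. Let $J=\lceil n^{-c_2/2}|E_H|\rceil$, where $c_2>0$ is the constant in \eqref{eq:energy} below.

Draw a uniform edge $e$ of $\Pi$. Reject it unless it lies within a cell and at most $\eta'\ell$ edges between different cells touch $N'(e)$. For each probe $T\subseteq N(e)$, form a schedule with $T_1=T$ and independent random probes $T_2,\dots,T_J$. Estimate $\E D_1$ for this schedule from $n$ independent simulations of the model. Accept $e$ if all these estimates are at most $0.005$. We make up to $n$ attempts, and $u,v$ are the ends in $\Gamma$ of the first accepted edge.

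\paragraph{Combining the probes:} Solve \eqref{eq:sdp} on the actual data for each of the accepted schedules. Choose the sign of each $w^T$ so that it has nonnegative $\nu_H$-correlation with the first of them. Define $w$ on $N(e)$ by $w_a=w^{\{a\}}_a$ at hubs, and arbitrarily elsewhere. While some probe $T$ of $r$ non-hubs has $w_a\ne w^T_a$ for at least half of its members, copy $w^T$ onto $T$. Stop after at most $|N(e)|$ copies.

\subsection{Refinement}

Let $e=uv$ be the accepted edge, with $u\in a$ and $v\in b$, and let $\cC$ be its cell. Label each piece $a'\in N(e)$ by $w_{a'}\hat x_{a'}$. A \emph{candidate} is obtained from this labeling by relabeling at most $2r$ non-hub pieces with members of their lists.

A \emph{move} relabels, again from the lists, a set $\cA$ of at most $4r$ non-hub pieces of $\cC$ in which every connected component contains $a$ or $b$. Thus $\cA$ and its neighbors in $\cC$ lie in $N(e)$. The move is \emph{improving} if it changes the product of the labels of $u$ and $v$, and strictly increases the likelihood of the edges of $\Gamma$ that lie within $\cC$ and touch $\cA$. We find a candidate with no improving move and output its product at $u$ and $v$.

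If any search above fails, the round makes an arbitrary choice.

\section{Optimal error probability}\label{sec:main}

\subsection{Upper bound}

\begin{theorem}\label{thm:upper}
Let $P\ne Q$, $\eta\in(0,1]$ and $M\ge1$. There are constants $n_0$ and $C$ such that, for every graph $G$ on $n\ge n_0$ nodes, the algorithm of Section~\ref{sec:alg} runs in time $n^C$ and satisfies
\[
\err_G(\hat\sigma)\le n^{\eta}\,U_G(I/2)+n^{-M}.
\]
\end{theorem}

\begin{remark}
The constants depend only on $P,Q,\eta$ and $M$. The exponent $C$ is very large. The theorem settles the complexity of the problem, and we do not propose the algorithm for practical use.
\end{remark}

\subsection{Lower bound}

\begin{theorem}\label{thm:lower}
Let $P\ne Q$, $\eta\in(0,1]$ and $M\ge1$. There is $n_0$ such that, for every graph $G$ on $n\ge n_0$ nodes and every estimator $\hat\sigma$,
\[
\err_G(\hat\sigma)\ge n^{-\eta}\,U_G(I/2)-n^{-M}.
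\]
\end{theorem}

The proof, in Appendix~\ref{app:lower}, replaces the weights on a random cut by samples from the density $\sqrt{pq}/z$. In~\cite{XJL} this change of measure is made at a single node. Here many cuts compete, and the work lies in controlling their overlaps.

\subsection{Absence of a computational gap}

Both bounds are linear in $U_G$, so they can be averaged over a random graph. Taking $\eta$ small gives the following.

\begin{corollary}\label{cor:gap}
Let $G_n$ be any deterministic or random graphs on $n$ nodes, independent of the labels. The following are equivalent.
\begin{enumerate}
\item[(i)] Some estimator recovers the communities with probability $1-n^{-\Omega(1)}$.
\item[(ii)] A polynomial-time algorithm recovers them with probability $1-n^{-\Omega(1)}$.
\item[(iii)] After each edge is deleted independently with probability $e^{-I/2}$, the graph $G_n$ is connected with probability $1-n^{-\Omega(1)}$.
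\end{enumerate}
\end{corollary}

\begin{example}[Degree correction]
Measure each pair $ij$ independently with an arbitrary probability $s_{ij}$. Condition (iii) then concerns the random graph with edge probabilities $(1-z)s_{ij}$. For instance, let $s_{ij}=\vartheta_i\vartheta_j\ell/n$, where the $\vartheta_i$ lie in a fixed compact subset of $(0,\infty)$ and have average $\bar\vartheta$. The usual count of isolated vertices shows that this graph is disconnected with probability $n^{o(1)}\min\{1,\sum_in^{-(1-z)\vartheta_i\bar\vartheta}\}$. This is therefore the optimal error.
\end{example}

\begin{example}[Long rings]
Let $0<\alpha<1$. Arrange cliques of size $C\ell$, with $C$ large, in rings of length $n^\alpha$ that share one clique. Join consecutive cliques by $b\ell$ edges. Disconnection is governed by the loss of two links in one ring, so recovery is possible when $b\tau>(1+\alpha)/2$. The threshold depends on $\alpha$, although the typical degree and the minimum cut do not. When $b\tau<1$, polynomially many links point the wrong way, and such a link can be corrected only by going around its ring.
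\end{example}

\section{Proof outline: Recovery algorithm}\label{sec:sketch}

We state one proposition for each stage and then deduce Theorem~\ref{thm:upper}.

\subsection{Analysis of the graph}

\begin{proposition}\label{prop:reg}
There are constants $c$ and $\varepsilon$ such that $U_G(\tau)\le n^{-\eta}$ implies \eqref{eq:standing} and $Z_G(\tau)\le n^{\eta/2}\bigl(U_G(\tau)+n^{-M-2}\bigr)$.
\end{proposition}

In the next four propositions the classes are fixed and the signs within them are correct. Let $\varphi_a$ be the number of edges inside the piece $a$ on which $\hat x_a$ and $x$ give different products.

\begin{proposition}\label{prop:pieces}
Let $c_1=\varepsilon c/4$.
\begin{enumerate}
\item[(a)] For each piece $a$, every cut of $\Gamma[a]$ has at least $c\ell/3$ edges, and $Z_{\Gamma[a]}(\tau-\varepsilon)\le n^{-c_1}$. Moreover, $\PP(\varphi_a>0)\le n^{-c_1}$ and $\E e^{\varepsilon\varphi_a}\le2$.
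\item[(b)] Step P4 can be carried out in polynomial time. With probability at least $1-n^{-M-3}$, every $\hat x_a$ is computed exactly and every list contains the true labeling of its piece.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:partition}
There is $C_\delta$, depending only on $\delta$ and $c$, such that $\Pi$ can be partitioned into clusters in polynomial time with at most $2\delta\vol(\Pi)$ edges between clusters. The cells can also be found in polynomial time. When initialization begins, at most $8L\delta\vol(\Pi)$ edges join different cells.
\end{proposition}

\subsection{Analysis of initialization}

The key point is that the failure probability in part (b) below is an arbitrarily high power of $1/n$, although a single piece may be misoriented with probability $n^{-O(1)}$.

\begin{proposition}\label{prop:init}
Let $B$ be large enough in terms of $\delta$ and the earlier constants, and let $H$ be a cluster with $E_H\neq\emptyset$.
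\begin{enumerate}
\item[(a)] Draw $e$ uniformly from $E_H$, and draw a schedule for each probe in $N(e)$. With probability $1-o(1)$, all these schedules have $\E D_1\le0.001$.
\item[(b)] Suppose a schedule has $T_1\ne\emptyset$ and $\E D_1\le0.01$. With probability at least $1-n^{-M-3}$, one of $\pm w^{T_1}$ agrees with $y$ both on $9/10$ of $T_1$ and on a set of $\nu_H$-measure at least $9/10$.
\end{enumerate}
\end{proposition}

\subsection{Analysis of a round}

\begin{proposition}\label{prop:round}
For suitable $\delta$ and $B$, a round takes polynomial time and errs with probability at most
\[
n^{\eta/3}\;\E\sum_{S}z^{|\partial S|}+Cn^{-M-2}.
\]
The sum runs over the cuts of $\Gamma$ that separate the selected pair.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume $U_G(\tau)\le n^{-\eta}$. Consider the run in which each round is given the true signs within classes. It coincides with the actual run until the first error. Its sequence of contractions is independent of $(\sigma,A)$, so Proposition~\ref{prop:round} applies to every round. A cut that separates the selected pair is destroyed when the pair is merged, so each cut of $G$ is counted in at most one round. The total error is therefore at most $n^{\eta/3}Z_G(\tau)+Cn^{-M-1}$. Proposition~\ref{prop:reg} completes the proof.
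\end{proof}

\section{Conclusion}\label{sec:conc}

For two communities and fixed weight distributions, the optimal exponent of exact recovery on any graph is given by a connectivity probability, and polynomial time suffices to reach it. Several questions remain.
\begin{enumerate}
\item When exact recovery is impossible, what is the optimal misclustering error on an arbitrary graph, and is it attainable efficiently? Our contraction scheme does not tolerate mistakes in earlier rounds.
\item Do the theorems hold when $P$ and $Q$ vary with $n$ or with the edge? Our proof uses the fact that the relevant cuts have $O(\log n)$ edges. It therefore does not cover the classical sparse SBM, in which the absence of each edge carries a little information.
\item Is there a computational gap on some graph when there are three or more communities with random labels?
\end{enumerate}

\appendix

\section{Proof of Proposition~\ref{prop:reg}}

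We begin with two lemmas that are also used later. The first is a variant of Karger's tree-packing count~\cite{Kar00}.

\begin{lemma}\label{lem:count}
Suppose every cut of a multigraph has at least $\lambda\ge4$ edges. Let $W$ be a nonempty set of vertices and $j\ge1$ an integer. The cuts with at most $j\lambda$ edges induce at most $\lambda(2|W|)^{4j}$ different partitions of $W$. For fixed $j$, these cuts can be listed in polynomial time.
\end{lemma}

\begin{proof}
By the theorem of Nash-Williams and Tutte, there are $\lfloor\lambda/2\rfloor\ge\lambda/4$ edge-disjoint spanning trees, and they can be found in polynomial time. A cut with at most $j\lambda$ edges contains at most $4j$ edges of one of these trees, and is determined by those edges. The subtree spanning $W$ consists of fewer than $2|W|$ paths between points of $W$ and branch points. The partition of $W$ is determined by which of these paths are crossed an odd number of times, and at most $4j$ of them are.
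\end{proof}

Write $U=U_G$, $Z=Z_G$ and $R(t)=\E K_t-1$. Then
\[
U(t)\le R(t)\le Z(t)\le\E(2^{K_t-1}-1)^2 .
\]

\begin{lemma}\label{lem:perc}
\begin{enumerate}
\item[(a)] If $0\le t<t'$ and $\alpha=\sqrt{1-t/t'}$, then $R(t)\le n^\alpha R(t')^{1-\alpha}$.
\item[(b)] Fix positive constants $c_0,\varepsilon,t_0,M'$. If $U(t_1)\le n^{-c_0}$ for some $t_1\le t_0$, then for all $t\ge t_1+\varepsilon$,
\[
\E(2^{K_t-1}-1)^2\le C\,U(t)+n^{-M'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let each edge appear at an independent exponential time of mean one. Then $K_t$ is the number of components at time $t$.

(a) Let $W_t$ be the number of edges between different components at time $t$, so that $R'(t)=-\E W_t$. List the components as $S_1,\dots,S_{K_t}$. The set $S_i$ is still a component at time $t'$ with conditional probability $e^{-(t'-t)|\partial S_i|}$, and $\sum_i|\partial S_i|=2W_t$. By Jensen's inequality,
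\[
R(t')\ge\E\sum_{i<K_t}e^{-(t'-t)|\partial S_i|}\ge R(t)\exp\Bigl(2(t'-t)\frac{R'(t)}{R(t)}\Bigr).
\]
So $f(t)=\log(R(t)/R(t'))$ satisfies $f\le-2(t'-t)f'$, which means that $f(t)/\sqrt{t'-t}$ is nonincreasing. Hence $f(t)\le\alpha f(0)\le\alpha\log(n/R(t'))$.

(b) The minimum cut $\lambda$ satisfies $e^{-t_1\lambda}\le U(t_1)$, so $\lambda\ge c_0\ell/t_0$. We follow a martingale argument of Aldous~\cite{Aldous}. Fix $k\ge1$. For a partition $\mathcal P$ of $V$, let $m(\mathcal P)$ be the expected time to reach at most $k$ components when the parts of $\mathcal P$ start out connected. Restarting the process at multiples of $t_1$ shows that $m\le t_1/(1-n^{-c_0})$.

Merge two parts of $\mathcal P$ and run both processes with the same clocks. Their numbers of components differ by at most one, and a state with $k+1$ components is left at rate at least $k\lambda/2$. So each merger lowers $m$ by an amount in $[0,2/(k\lambda)]$. While there are more than $k$ components, these decrements sum to one over the edges between components.

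For $0<\alpha<1$, the inequality $e^{-s}\le1-s+s^2/2$ now shows that $\exp\{\alpha k\lambda\,(m(\mathcal P_t)+(1-\alpha)t)\}$ is a supermartingale until $K_t\le k$. Therefore
\[
\PP(K_t>k)\le\exp\Bigl\{-\alpha k\lambda\Bigl((1-\alpha)t-\frac{t_1}{1-n^{-c_0}}\Bigr)\Bigr\}.
\]
With $\alpha=\varepsilon/(2t_0+2\varepsilon)$, this is at most $n^{-c'k}$ for a constant $c'>0$ and all $t\ge t_1+\varepsilon$. Split the expectation according to whether $K_t$ exceeds a large constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
As above, every cut has at least $c\ell$ edges with $c=\eta/\tau$. Let $u_*=\max\{U(\tau),n^{-M-2}\}\le n^{-\eta}$. Lemma~\ref{lem:perc}(b) gives $R(\tau+\varepsilon)\le Cu_*$. Take $\varepsilon$ so small that $(M+3)\sqrt{4\varepsilon/\tau}\le\eta/4$. Part (a) then gives
\[
U(\tau-3\varepsilon)\le R(\tau-3\varepsilon)\le Cn^{\eta/4}u_*\le n^{-\eta/2}.
\]
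Apply part (b) again, with $t_1=\tau-3\varepsilon$. We obtain $Z(\tau)\le Z(\tau-2\varepsilon)\le n^{\eta/2}u_*\le1$.
\end{proof}

\section{Proofs of Propositions~\ref{prop:pieces} and~\ref{prop:partition}}

\subsection{Pieces}

\begin{proof}[Proof of Proposition~\ref{prop:pieces}]
(a) We may assume that $a$ has at least two vertices. Write $\partial_aS=E(S,a\setminus S)$. For a cut with $\beta(S)\le\beta(a\setminus S)$, condition \eqref{eq:linked} gives $c\ell\le|\partial_aS|+\beta(S)\le3|\partial_aS|$.

Let $W$ be the set of vertices of $a$ that meet $\partial a$, so $1\le|W|\le8L\ell$. Put $t=\tau-2\varepsilon$. We claim that, for every $W'\subseteq W$,
\begin{equation}\label{eq:coset}
\sum_{S\subseteq a:\ S\cap W=W'}e^{-t|\partial_aS|}\le\sum_{S\subseteq a:\ S\cap W=\emptyset}e^{-t|\partial_aS|}\le1+Z_\Gamma(t)\le2 .
\end{equation}
Delete each edge of $\Gamma[a]$ with probability $e^{-t}$. The left side is the expected number of unions of components that meet $W$ in $W'$. For each outcome, this number is either zero or equal to the corresponding number for $W'=\emptyset$. This proves the first inequality. The second holds because $\partial_aS=\partial S$ when $S$ avoids $W$.

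Now let $\lambda=c\ell/3$. Group the cuts of $\Gamma[a]$ with size in $[j\lambda,(j+1)\lambda)$ by the partition they induce on $W$. Lemma~\ref{lem:count} and \eqref{eq:coset} give
\[
Z_{\Gamma[a]}(\tau-\varepsilon)\le\sum_{j\ge1}2\lambda(16L\ell)^{4j+4}e^{-\varepsilon j\lambda}\le n^{-c_1}.
\]
The labeling $\hat x_a$ differs from $x$ by a given cut $S$ with probability at most $e^{-\tau|\partial_aS|}$. The two bounds on $\varphi_a$ follow.

(b) The cell in P4 is a proper subset of $\Pi$, because P1 did not end the round. Start from its vertex set, and split a set $a$ whenever some $S$ violates \eqref{eq:linked}. A violation can be found by computing a minimum cut for each of the $n^{O(1)}$ partitions of $W$.

Suppose $S$ is a violation with $\beta(S)\le\beta(a\setminus S)$. Then $c\ell\le|\partial S|\le\frac32\beta(S)$, and so
\[
|\partial S|\le|\partial(a\setminus S)|\le|\partial a|-\beta(S)/2\le|\partial a|-c\ell/3 .
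\]
The splitting therefore has depth at most $24L/c$ and produces fewer than $B_0$ pieces. Each use of P4 lowers the number of pieces, so at most $B_0n$ pieces appear in a round.

Fix one of them. By (a), the probability that some maximizer of its likelihood differs from $x$ by a cut with more than $L\ell$ edges is at most $e^{-\varepsilon L\ell}=n^{-M-5}$. Suppose this happens for no piece. A cell in P4 has at most $1/(c\delta)$ old pieces. By Lemma~\ref{lem:count}, the product of their lists has polynomial size, and by induction it contains the truth. Restrict its members to a new piece, and flip them along all cuts with at most $L\ell$ edges. Together with the restrictions themselves, this gives a polynomial family that contains every maximizer up to sign. We select $\hat x_a$ from it, and the resulting list contains the truth.
\end{proof}

\subsection{Clusters and cells}

We use a decomposition into sublinear expanders, in the spirit of~\cite{KS,AALO}. Put $\psi(s)=\log_2(2s/(c\ell))$. Call a nonempty $S\subset H$ \emph{sparse} if $\vol(S)\le\vol(H)/2$ and
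\[
|E(S,H\setminus S)|<\delta\vol(S)/\psi(\vol S)^2 .
\]

\begin{lemma}\label{lem:level}
Suppose that no set $\{f>t\}$ or $\{f<t\}$ is sparse. Let $s\ge c\ell$, and let $\pi$ be a distribution on $H$ with $\pi(a)\le d_a/s$ for all $a$. Then
\[
\Var_\pi f\le C\delta^{-2}\psi(s)^5s^{-1}\cE(f),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Subtract a $\nu_H$-median from $f$. By symmetry, it suffices to bound $\sum_a\pi(a)f_+(a)^2$. For $i\ge0$, let $s_i=2^ic\ell$, and let $t_i$ be the least $t\ge0$ with $\vol\{f>t\}<s_i$. Then $t_0=\max f_+$, and $t_i=0$ for large $i$.

For $t_{i+1}<t<t_i$, at least $\delta s_i/(i+2)^2$ edges of $E_H$ leave $\{f>t\}$. All of them touch $\{f>t_{i+1}\}$, and fewer than $2s_i$ edges do so. Integrating over $t$ and applying the Cauchy--Schwarz inequality gives
\[
(t_i-t_{i+1})\,\delta s_i/(i+2)^2\le\sqrt{2s_i\,\cE(f)} .
\]
Summing these increments, we get $t_i^2\le C(i+2)^4\cE(f)/(\delta^2s_i)$. Let $k$ be the largest index with $s_k\le s$. Since $\pi\{f>t_{i+1}\}\le2s_i/s$,
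\[
\sum_a\pi(a)f_+(a)^2\le t_k^2+\sum_{i<k}t_i^2\,\frac{2s_i}{s}\le\frac{C\psi(s)^5}{\delta^2s}\,\cE(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
Apply Lemma~\ref{lem:level} three times: to the uniform distribution on $\{a,b\}$ with $s=c\ell$, to $\nu_H$ with $s=\vol(H)\le n^2$, and to $\pi_T$ with $s=B\ell$. This gives \eqref{eq:cluster}, with a suitable $C_\delta$, for every $f$ that has no sparse level set.

The conditions \eqref{eq:cluster} are polynomially many eigenvalue conditions. If one fails, a violating $f$ has a sparse level set $S$, and we split $H$ along it. Charge the edges that are cut to the pieces of $S$, in proportion to their degrees. Between successive charges to one piece, $\psi(\vol S)\ge1$ drops by at least one. So at most $\delta\vol(\Pi)\sum_ii^{-2}\le2\delta\vol(\Pi)$ edges are cut in total.

The cuts in P3 are found by computing a minimum cut between every two disjoint sets of $B_0$ pieces.

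Finally, suppose that P4 finds no cell. Let $m$ be the number of edges between cells, and $k$ the number of cells with at least $B_0$ pieces. Step P3 made at most $k$ splits, so $m\le2\delta\vol(\Pi)+2L\ell k$. Each of these $k$ cells has volume above $\ell/\delta$ or more than $8L\ell$ outgoing edges. Hence $k\le\delta\vol(\Pi)/\ell+2m/(8L\ell)$, and $m\le8L\delta\vol(\Pi)$ follows.
\end{proof}

\section{Proof of Proposition~\ref{prop:init}}

Throughout this appendix, $\hat x_a$ denotes the exact maximizer. We use two published results.

\begin{lemma}[Tropp~\cite{Tropp}]\label{lem:tropp}
Let $W_j$ be independent positive semidefinite $k\times k$ matrices with $\|W_j\|\le b$ and $\|\sum_j\E W_j\|\le\mu b$, where $\mu\le1$. Then $\PP(\|\sum_jW_j\|\ge tb)\le k\mu^t$ for $t\ge3$.
\end{lemma}

\begin{lemma}[Chen, Chewi and Niles-Weed~\cite{CCN}]\label{lem:lsi}
Let $W$ be a random vector, in any dimension, with $\E\exp(|W-W'|^2/s^2)\le4$ for an independent copy $W'$. Let $g$ be an independent Gaussian vector with independent $N(0,2s^2)$ coordinates. Then $W+g$ satisfies a logarithmic Sobolev inequality with constant $Cs^2$, where $C$ is absolute.
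\end{lemma}

By tensorization and the Herbst argument, a $1$-Lipschitz function of any number of independent vectors as in Lemma~\ref{lem:lsi} exceeds its mean by $t$ with probability at most $\exp(-t^2/(Cs^2))$.

\subsection{Removing a few edges controls the noise}

The next lemma uses the barrier method of Batson, Spielman and Srivastava~\cite{BSS}, with a high power in the potential as in Lee and Sun~\cite{LS}.

\begin{lemma}\label{lem:barrier}
Let $(\zeta_e)_{e\in E}$ be vectors with $\sum_e\zeta_e\zeta_e^\top=\mathrm{Id}$ and $|\zeta_e|^2\le\rho$. Let $N_e$ be independent and centered, with $|N_e|\le2$. Let $0<\alpha<1$, and suppose $k=\lfloor\alpha^2/(400\rho)\rfloor\ge1$. Then there is a random set $F\subseteq E$ with $\E|F|\le2^{1-k}|E|$ such that
\[
\sum_{e\notin F}N_e\zeta_e\zeta_e^\top\succeq-4\alpha\,\mathrm{Id}.
\]
\end{lemma}

\begin{proof}
Order $E$ at random. We process the first $\lceil|E|/2\rceil$ elements and obtain the bound $-2\alpha\,\mathrm{Id}$ for them. The other elements are treated separately in the same way, in reverse order. At each step, the next vector $\zeta$ satisfies $\E[\zeta\zeta^\top\mid\text{past}]\preceq(2/|E|)\mathrm{Id}$.

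Start from $\Lambda=\alpha\,\mathrm{Id}$ and put $s_0=\alpha/(100k)$. When $e$ arrives, set $\Lambda_+=\Lambda+(\alpha/|E|)\mathrm{Id}$. If $\zeta_e^\top\Lambda_+^{-1}\zeta_e>s_0$, put $e$ in $F$ and replace $\Lambda$ by $\Lambda_+$. Otherwise replace $\Lambda$ by $\Lambda_++N_e\zeta_e\zeta_e^\top$. The matrix $\Lambda$ stays positive definite, which gives the matrix inequality.

We claim that $\tr\Lambda^{-k}$ is a supermartingale. Suppose $e\notin F$. For $|t|\le2$, let
\[
\Phi(t)=\tr(\Lambda_++t\zeta\zeta^\top)^{-k},\qquad m_i=\zeta^\top(\Lambda_++t\zeta\zeta^\top)^{-i}\zeta .
\]
The sequence $m_i$ is log-convex, $m_1\le2s_0$, and $\Phi'=-km_{k+1}$. Therefore
\[
\Phi''=k\sum_{i=1}^{k+1}m_im_{k+2-i}\le(k+1)m_1|\Phi'|\le4ks_0|\Phi'| .
\]
It follows that $|\Phi'(t)|\le2|\Phi'(0)|$ and $\E\Phi(N_e)\le\Phi(0)+16ks_0|\Phi'(0)|$. Averaging over $e$, the expected increase over $\tr\Lambda_+^{-k}$ is at most $(\alpha/|E|)\,k\tr\Lambda_+^{-k-1}$. By convexity, this is at most $\tr\Lambda^{-k}-\tr\Lambda_+^{-k}$. The claim follows.

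The dimension is at most $\rho|E|$, so $\E\tr\Lambda_+^{-k}\le\rho|E|\alpha^{-k}$ at every step. We also have
\[
\Lambda_+^{-1}\preceq(2/\alpha)\mathrm{Id}+(\alpha/2)^{k-1}\Lambda_+^{-k},\qquad 2\rho/\alpha\le s_0/2 .
\]
By Markov's inequality, each step adds an element to $F$ with probability at most
\[
\frac2{s_0}\Bigl(\frac\alpha2\Bigr)^{k-1}\frac{2}{|E|}\,\rho|E|\alpha^{-k}=\frac{800k\rho}{\alpha^2}\,2^{-k}\le2^{1-k}.\qedhere
\]
\end{proof}

\subsection{Accuracy on average: part (a)}

The program \eqref{eq:sdp} is unchanged if both $Y_e$ and $X_{ab}$ are multiplied by $y_ay_b$. We make this change for the rest of the appendix. Since $\chi$ is odd and the Gaussians are symmetric, \eqref{eq:Y} becomes
\begin{equation}\label{eq:gauge}
Y_e=\chi(\xi_e+g'_e)\,\chi(\omega_{a,e}+g'_{a,e})\,\chi(\omega_{b,e}+g'_{b,e}),\qquad\omega_{a,e}=y_a\hat x_a(u)x_u .
\end{equation}
The $g'$ are again $N(0,16/\varepsilon)$ and independent of everything else. The vector $\omega_a=(\omega_{a,e})_e$ depends only on the labels and weights inside $a$. So the $\omega_a$ and the $\xi_e$ are all independent. By \eqref{eq:linked}, at most $2\varphi_a$ entries of $\omega_a$ equal $-1$.

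Given $\omega$, the $Y_e$ are independent and bounded by one. Their conditional mean is $\theta$, except on a set $F'$ of edges with $\E|F'|\le2n^{-c_1}|E_H|$.

Equip the functions on $H$, modulo constants, with the inner product $\cE$. Let $\zeta_e$ represent $f\mapsto f(a)-f(b)$ for $e=ab$. Then $\sum_e\zeta_e\zeta_e^\top=\mathrm{Id}$, and $|\zeta_e|^2\le C_\delta/\ell$ by \eqref{eq:cluster}. Apply Lemma~\ref{lem:barrier} conditionally on $\omega$, with $\alpha=\theta/8$ and $N_e=Y_e-\E[Y_e\mid\omega]$.

A feasible $X$ is the Gram matrix of unit vectors $f(a)$, and $1-X_e=\frac12|f(a)-f(b)|^2\in[0,2]$. Writing $\cE_X=\sum_e(1-X_e)$ and $\Xi=4|F|+4|F'|$, we obtain
\begin{equation}\label{eq:energy}
\sum_eY_e(1-X_e)\ge\frac\theta2\,\cE_X-\Xi\quad\text{for all feasible }X,\qquad\E\,\Xi\le n^{-c_2}|E_H| .
\end{equation}
The constant $c_2\in(0,1]$ depends on $\delta$ but \emph{not} on $B$.

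Now let all of $T_1,\dots,T_J$ be independent random probes. We claim that, with probability at least $1-n^{-2}$,
\begin{equation}\label{eq:absorb}
h\sum_j\Var_{\pi_j}f\le\frac\theta{32}\,\cE(f)\qquad\text{for all }f,
\end{equation}
where empty terms contribute zero. Each variance is at most $b\,\cE(f)$, with $b=C_\delta B^{-3/4}/\ell$. By \eqref{eq:congestion} and \eqref{eq:cluster},
\[
\E\Var_{\pi_j}f\le\frac{\ell^C\vol(H)}{|E_H|}\Var_{\nu_H}f\le\frac{\ell^{C'}}{|E_H|}\,\cE(f).
\]
Since $J-1\le n^{-c_2/2}|E_H|$, Lemma~\ref{lem:tropp} applies to the terms $j\ge2$ with $\mu=n^{-c_2/3}$ and $t=9/c_2$. So, with probability at least $1-n^{-2}$, the left side of \eqref{eq:absorb} is at most $(1+9/c_2)C_\delta B^{-1/4}\cE(f)$. This proves the claim for large $B$.

Assume \eqref{eq:absorb}, and let $X$ solve \eqref{eq:sdp}. The quantity $D_j$ is the variance under $\pi_j$ of the vectors $f(a)$. Hence $h\sum_jD_j\le\theta\cE_X/16$. Compare $X$ with the all-ones matrix and use $1-s^2\le2(1-s)$. This gives
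\[
\sum_eY_e(1-X_e)\le2\kappa\,\cE_X+2h\sum_jD_j\le\frac\theta4\,\cE_X .
\]
Together with \eqref{eq:energy}, we get $\theta\cE_X\le4\Xi$, and so $h\sum_jD_j\le\Xi/4$.

The event \eqref{eq:absorb} is symmetric in the probes. The expectation of $D_1$ on this event is therefore at most $\E\,\Xi/(4hJ)\le n^{-c_2/2}$. By Markov's inequality, the schedule has $\E D_1>0.001$ with probability at most $n^{-2}+1000n^{-c_2/2}$. Each $N(e)$ contains at most $\ell^C$ probes. Passing from one random probe in $N(e)$ to all of them multiplies this probability by at most $\ell^C+1$. This proves part (a).

\subsection{Concentration: part (b)}

We use the stability of strongly concave programs, familiar from learning theory~\cite{BE}. Write $\|X\|_\pi^2=\sum_{a,b}\pi_1(a)\pi_1(b)X_{ab}^2$. Let $X$ and $X'$ solve \eqref{eq:sdp} for the data $Y$ and $Y'$. Adding their optimality conditions gives
\begin{align*}
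2\kappa\sum_e(X_e-X'_e)^2+2h\|X-X'\|_\pi^2&\le\sum_e(Y_e-Y'_e)(X_e-X'_e)\\
&\le\frac{|Y-Y'|^2}{8\kappa}+2\kappa\sum_e(X_e-X'_e)^2 .
\end{align*}
Thus $D_1$ is a $(16\kappa h)^{-1/2}$-Lipschitz function of $Y$. By \eqref{eq:gauge}, $Y$ is a $\sqrt3$-Lipschitz function of the independent blocks $\xi_e+g'_e$ and $\omega_a+g'_a$.

For an independent copy, $|\omega_a-\omega_a'|^2\le8(\varphi_a+\varphi'_a)$. By Proposition~\ref{prop:pieces}(a), Lemma~\ref{lem:lsi} applies to $\omega_a$ with $s^2=8/\varepsilon$. It applies to $\xi_e$ with the same $s$. Hence, for large $B$,
\[
\PP(D_1>0.015)\le\exp\bigl(-c'\varepsilon\kappa\sqrt B\,\ell\bigr)\le n^{-M-3},
\]
where $c'>0$ is absolute.

It remains to analyze the rounding. Some column $b$ has $\sum_a\pi_1(a)(1-X_{ab})\le D_1$, so its signs are wrong on $\pi_1$-measure at most $D_1$. For every sign vector $w$, the score $\sum_{a,b}\pi_1(a)\pi_1(b)X_{ab}w_aw_b$ is within $D_1$ of $(\sum_a\pi_1(a)w_a)^2$. The selected vector therefore has $(\sum_a\pi_1(a)w_a)^2\ge1-6D_1$. Up to sign, it is wrong on $\pi_1$-measure at most $3D_1$. It is thus wrong on at most a fraction $6D_1\le0.09$ of $T_1$, and on $\nu_H$-measure at most $0.09$.

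The same strong concavity shows that it suffices to solve \eqref{eq:sdp} to inverse-polynomial accuracy. \qed

\section{Proof of Proposition~\ref{prop:round}}

If the round ends with the likelihood ratio test or in P1, the claim follows from the Bhattacharyya bound and Proposition~\ref{prop:pieces}(b). So assume that it reaches initialization. All lists have polynomial size and $r$ is a constant. Hence there are polynomially many probes, candidates and moves, and the running time is polynomial.

\subsection{Selection and initialization succeed}

A given piece lies in $N'(e)$ for at most $C_0\ell$ edges $e$, where $C_0=\Delta\sum_{i\le B_1}(\Delta/\gamma)^i$ does not depend on $\delta$. Let $e$ be a uniform edge of $\Pi$. By Proposition~\ref{prop:partition}, it joins different cells with probability at most $16L\delta$. The expected number of edges between cells that touch $N'(e)$ is at most $32LC_0\delta\ell$. We fix $\delta$ so small that the first test is passed with probability at least $0.9$.

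By Proposition~\ref{prop:init}(a) and Hoeffding's inequality, each attempt is then accepted with probability at least $1/2$. Errors in computing $\hat x_a$ within a simulation change the mean of $D_1$ by only $o(1)$. So, except with probability $e^{-\Omega(n)}$, an edge is accepted and all its schedules have $\E D_1\le0.01$. Fix such a selection. It is independent of the data.

Except with probability $Cn^{-M-2}$, the following three events hold:
\begin{itemize}
\item the conclusion of Proposition~\ref{prop:pieces}(b);
\item the conclusion of Proposition~\ref{prop:init}(b), for every probe in $N(e)$;
\item fewer than $r$ pieces of $N(e)$ have $\varphi_{a'}>0$.
\end{itemize}
By independence, the last event fails with probability at most $(\ell^Cn^{-c_1})^r$, which is small enough for large $B$.

On these events, the aligned vectors $w^T$ all approximate $y$ or all approximate $-y$. A global sign does not affect $x_ux_v$, so assume the former. Then $w$ is correct at every hub. Each copy step lowers the number of mistakes, since at least $0.4r$ members of $T$ were wrong before it and at most $0.1r$ are wrong afterwards. When no copy is possible, fewer than $r$ mistakes remain, because $r$ mistakes would form a probe that calls for a copy.

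The initial labeling is therefore exactly right outside fewer than $2r$ non-hub pieces. In particular, the truth is a candidate.

\subsection{Refinement reduces to local cuts}

For a set $S$ of vertices in the cell $\cC$, let $\partial_\cC S$ be the set of edges of $\partial S$ with both ends in the cell. Let $\mathcal S$ be the family of sets $S$ that contain exactly one of $u,v$ and lie within at most $4r$ pieces of $N(e)\cap\cC$. Suppose that, for every $S\in\mathcal S$, flipping $x$ on $S$ strictly lowers the likelihood of $\partial_\cC S$. Then the truth has no improving move.

Consider a candidate with the wrong product at $u$ and $v$. It is wrong on at most $4r$ pieces, none of them a hub. Among its wrong pieces in $\cC$, let $\cA$ be the union of the connected components that contain $a$ or $b$. The other pieces of $\cC$ adjacent to $\cA$ are labeled correctly. Restoring the truth on $\cA$ is thus an improving move.

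So the output is correct. By the Bhattacharyya bound, it remains to estimate $\sum_{S\in\mathcal S}z^{|\partial_\cC S|}$.

\subsection{Comparing local cuts with cuts of $\Gamma$}

Let $\inn(S)$ be the number of edges of $\partial S$ that lie inside a piece. For any family $\cA$ of pieces, Proposition~\ref{prop:pieces}(a) gives
\begin{equation}\label{eq:product}
\sum_{S\subseteq\bigcup\cA}e^{-(\tau-\varepsilon)\inn(S)}\le4^{|\cA|}.
\end{equation}
Hence the sets $S\in\mathcal S$ with $|\partial_\cC S|>L\ell$ contribute at most $\ell^Ce^{-\varepsilon L\ell}\le n^{-M-2}$.

Now let $S\in\mathcal S$ have $|\partial_\cC S|\le L\ell$. It splits at most $3L/c$ pieces. Move each split piece entirely to the side that carries more of its outgoing edges. By \eqref{eq:linked}, the resulting division of $\cC$ is crossed by at most $2L\ell$ edges. By P3, one of its sides has fewer than $B_0$ pieces.

So either $S$ or its complement in the cell meets at most $B_1$ pieces. Call this set $\bar S$, and call these pieces its support. If $\bar S$ is the complement, then $\cC$ has at most $B_1+4r$ pieces. In all cases there are at most $\ell^C$ possible supports.

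Any two pieces are joined by at most $8L\ell$ edges. A support piece that is a single vertex therefore meets at most $8L\ell B_1+L\ell\le\Delta\ell$ edges of $E_\cC$. Any other piece meets at most $8L\ell$ edges. Link two support pieces if at least $\gamma\ell$ edges join them, and let $S'$ be the part of $\bar S$ in the linked components that contain $a$ or $b$. Then $S'$ separates $u$ from $v$, and all its pieces lie in $N'(e)$.

At most $\eta'\ell$ edges of $\partial S'$ leave the cell, by the selection rule. At most $B_1^2\gamma\ell=\eta'\ell$ of them go to $\bar S\setminus S'$. The others belong to $\partial_\cC S$ and are not counted by $\inn(\bar S\setminus S')$. Therefore
\[
|\partial_\cC S|\ge|\partial S'|+\inn(\bar S\setminus S')-2\eta'\ell .
\]
The pair $(S',\bar S\setminus S')$ determines $S$ up to complementation in the cell. Sum over $\bar S\setminus S'$ using \eqref{eq:product}, and note that $z^{-2\eta'\ell}=n^{\eta/4}$. We obtain
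\[
\sum_{S\in\mathcal S}z^{|\partial_\cC S|}\le\ell^Cn^{\eta/4}\sum_{S'\text{ separating }u,v}z^{|\partial S'|}+n^{-M-2}.
\]
This proves the proposition. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

We may assume $U(\tau)\ge n^{-M}$. We prove that $\err_G(\hat\sigma)\ge n^{-3\eta}U(\tau)$, which suffices because $\eta$ is arbitrary. The constants $\varepsilon$ and $L$ are chosen afresh in this appendix. Let $\sigma^S$ be $\sigma$ flipped on $S$.

\subsection{A family of small cuts}

Le Cam's two-point bound for $\sigma$ and $\sigma^S$ gives $\err_G(\hat\sigma)\ge\frac14z^{2|\partial S|}$ for every cut $S$. We may therefore assume that every cut has at least $\lambda=\eta\ell/(4\tau)$ edges. Lemma~\ref{lem:count}, with $W=V$, then gives a constant $t_0\ge\tau$ with $Z(t_0)\le1/n$.

Let $t_1\in[\tau,t_0]$ be minimal with $U(t_1)\le n^{-\eta}$. Then $U(t_1)=\min\{U(\tau),n^{-\eta}\}\ge n^{-M}$. Put $t=t_1+2\varepsilon$. For a small enough constant $\varepsilon$, Lemma~\ref{lem:perc}(a) gives
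\[
R(t)\ge n^{-\eta}U(t_1)\ge\max\{n^{-2\eta}U(\tau),\,n^{-M-1}\}.
\]
Lemma~\ref{lem:perc}(b) gives $Z(t_1+\varepsilon)\le1$ and $\E(2^{K_t-1}-1)^2\le CR(t)$.

Let $\mathcal S$ be the family of cuts with at most $L\ell$ edges, where $L=(M+2)/\varepsilon$. The other cuts contribute at most $n^{-M-2}$ to $Z(t)$. Since $2^{K_t-1}-1$ counts the cuts whose edges are all deleted,
\begin{equation}\label{eq:moments}
Z'=\sum_{S\in\mathcal S}e^{-t|\partial S|}\ge\frac{R(t)}2,\qquad\sum_{S,T\in\mathcal S}e^{-t|\partial S\cup\partial T|}\le CZ' .
\end{equation}

\subsection{Change of measure}

Define a law $\QQ$ as follows. Draw $\sigma$ uniformly, and independently draw $S\in\mathcal S$ with probability $e^{-t|\partial S|}/Z'$. Draw the weights on $\partial S$ from the density $\sqrt{pq}/z$, and the other weights as in the model. Given $S$, the pairs $(\sigma,A)$ and $(\sigma^S,A)$ have the same law. So every estimator fails with $\QQ$-probability at least $1/2$.

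For a set $F$ of edges, let $\mathcal Y(F)=\sum_{ij\in F}\sigma_i\sigma_j\log\frac pq(A_{ij})$. The density of $(\sigma,A)$ under $\QQ$ with respect to $\PP$ is
\[
\Lambda=\frac1{Z'}\sum_{T\in\mathcal S}e^{-t|\partial T|}\,z^{-|\partial T|}\,e^{-\mathcal Y(\partial T)/2}.
\]
Condition on $S$, $\sigma$ and the weights on $\partial S$. Each edge outside $\partial S$ contributes a factor of mean $z$ to $e^{-\mathcal Y(\partial T)/2}$. Since $1/z\le e^t$, the conditional expectation of $\Lambda$ under $\QQ$ is at most
\begin{equation}\label{eq:cond}
\frac{e^{\mathcal Y^*/2}}{Z'}\sum_{T\in\mathcal S}e^{-t|\partial T\setminus\partial S|},\qquad\text{where }\ \mathcal Y^*=\max_{T\in\mathcal S}|\mathcal Y(\partial T\cap\partial S)| .
\end{equation}
By \eqref{eq:moments}, the sum in \eqref{eq:cond} has $\QQ$-expectation at most $C$.

We next bound $\mathcal Y^*$. The edges of $\partial S$ have at most $2L\ell$ endpoints. By Lemma~\ref{lem:count}, there are only $\ell^C$ different sets $F=\partial T\cap\partial S$.

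Under $\QQ$, given $S$, the values $\log\frac pq(A_{ij})$ on $\partial S$ are independent, identically distributed, and independent of $\sigma$. They have all moments, because $(p/q)^{1/2}$ and $(q/p)^{1/2}$ are integrable against $\sqrt{pq}$. Given these values, $\mathcal Y(F)$ is a quadratic polynomial in $\sigma$, and its monomials are distinct because $G$ is simple. Bonami's inequality $\|f\|_{2k}\le(2k-1)\|f\|_2$ for such polynomials gives $\E_\QQ|\mathcal Y(F)|^{2k}\le C_k\ell^k$ for every $k$. Taking $k$ large, we find that $\mathcal Y^*\le\ell^{2/3}$ with $\QQ$-probability $1-o(1)$.

Two applications of Markov's inequality now show that
\[
\Lambda\le\Lambda_0:=Ce^{\ell^{2/3}}/Z'
\]
with $\QQ$-probability at least $3/4$. Therefore
\[
\err_G(\hat\sigma)\ge\frac{\QQ(\hat\sigma\ne\pm\sigma,\ \Lambda\le\Lambda_0)}{\Lambda_0}\ge\frac1{4\Lambda_0}\ge n^{-3\eta}U(\tau).\qquad\qed
\]

\begin{thebibliography}{99}\small
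\bibitem{Abbe} E. Abbe. Community detection and stochastic block models: recent developments. \emph{J. Mach. Learn. Res.}, 2018.
\bibitem{ABS} E. Abbe, F. Baccelli and A. Sankararaman. Community detection on Euclidean random graphs. \emph{Inf. Inference}, 2021.
\bibitem{ABBS} E. Abbe, A. S. Bandeira, A. Bracher and A. Singer. Decoding binary node labels from censored edge measurements: phase transition and efficient recovery. \emph{IEEE Trans. Netw. Sci. Eng.}, 2014.
\bibitem{AB} E. Abbe and E. Boix-Adser\`a. An information-percolation bound for spin synchronization on general graphs. \emph{Ann. Appl. Probab.}, 2020.
\bibitem{Aldous} D. Aldous. Weak concentration for first passage percolation times on graphs and general increasing set-valued processes. \emph{ALEA}, 2016.
\bibitem{AALO} V. L. Alev, N. Anari, L. C. Lau and S. Oveis Gharan. Graph clustering using effective resistance. \emph{ITCS}, 2018.
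\bibitem{Arts} L. Arts. A threshold constant for exact community recovery in the degree-corrected Poisson stochastic block model. arXiv:2609.15793, 2026.
\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 2012.
\bibitem{BE} O. Bousquet and A. Elisseeff. Stability and generalization. \emph{J. Mach. Learn. Res.}, 2002.
\bibitem{CKS} C. Chekuri, S. Khanna and F. B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. \emph{STOC}, 2005.
\bibitem{CCN} H.-B. Chen, S. Chewi and J. Niles-Weed. Dimension-free log-Sobolev inequalities for mixture distributions. \emph{J. Funct. Anal.}, 2021.
\bibitem{CKST} Y. Chen, G. Kamath, C. Suh and D. Tse. Community recovery in graphs with locality. \emph{ICML}, 2016.
\bibitem{CSG} Y. Chen, C. Suh and A. J. Goldsmith. Information recovery from pairwise measurements. \emph{IEEE Trans. Inform. Theory}, 2016.
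\bibitem{GMZZ} C. Gao, Z. Ma, A. Y. Zhang and H. H. Zhou. Community detection in degree-corrected block models. \emph{Ann. Statist.}, 2018.
\bibitem{GNW} J. Gaudio, X. Niu and E. Wei. Exact community recovery in the geometric SBM. \emph{SODA}, 2024.
\bibitem{GHKM} V. Guruswami, J.-T. Hsieh, P. K. Kothari and P. Manohar. Efficient algorithms for semirandom planted CSPs at the refutation threshold. \emph{FOCS}, 2023.
\bibitem{HWX} B. Hajek, Y. Wu and J. Xu. Achieving exact cluster recovery threshold via semidefinite programming: extensions. \emph{IEEE Trans. Inform. Theory}, 2016.
\bibitem{Kar00} D. R. Karger. Minimum cuts in near-linear time. \emph{J. ACM}, 2000.
\bibitem{Kar20} D. R. Karger. A phase transition and a quadratic time unbiased estimator for network reliability. \emph{STOC}, 2020.
\bibitem{KS} J. Koml\'os and E. Szemer\'edi. Topological cliques in graphs II. \emph{Combin. Probab. Comput.}, 1996.
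\bibitem{LS} Y. T. Lee and H. Sun. Constructing linear-sized spectral sparsification in almost-linear time. \emph{FOCS}, 2015.
\bibitem{PW} Y. Polyanskiy and Y. Wu. Application of the information-percolation method to reconstruction problems on graphs. \emph{Math. Stat. Learn.}, 2020.
\bibitem{Tropp} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 2012.
\bibitem{XJL} M. Xu, V. Jog and P.-L. Loh. Optimal rates for community estimation in the weighted stochastic block model. \emph{Ann. Statist.}, 2020. arXiv:1706.01175.
\end{thebibliography}

\end{document}
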